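\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\bv}{\mathbf v}
\newcommand{\tU}{\tilde U}
\newcommand{\tP}{\tilde P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfk}{\mathsf k}
\newcommand{\sfm}{\mathsf m}
\newcommand{\sfu}{\mathsf u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{Converging shock waves without symmetry:\\ stability of the Guderley collapse up to finite codimension}
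\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that Guderley's self-similar converging shock is nonlinearly stable, up to finite codimension, under perturbations with no symmetry. The result holds for the non-isentropic Euler equations in two and three dimensions, for every adiabatic exponent $\ga\in(1,3]$, and with zero or small positive pressure ahead of the shock. After a correction taken from a fixed finite-dimensional space, every small smooth deformation of the front and of the flow behind it collapses to a point with Guderley's asymptotics. We also show that only finitely many linear modes grow, which confirms the cut-off in angular wave number that has been observed numerically.
\end{abstract}

\tableofcontents

\section{Introduction}

A converging shock strengthens as its area shrinks. In the self-similar solution found by Guderley \cite{Gu}, a round shock runs into a cold gas at rest and reaches the centre with infinite speed and pressure. Jang, Liu and Schrecker constructed this solution rigorously \cite{JLS23} and continued it as a reflected shock \cite{JLS24}. The fronts produced in laser fusion or in shock tubes are never exactly round, so one wants to know how much of the picture survives without symmetry. Some instability has long been expected \cite{Br}; the question is its extent. In the geometrical approximation of Chester, Chisnell and Whitham, corrugations of all wave numbers grow relative to the radius \cite{GBB}, and the collapse would have infinite codimension. Computations with the full linearised equations suggest instead that there is a cut-off wave number \cite{MSI}. In this paper we prove that the second picture is correct, both linearly and nonlinearly.

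The Euler equations for an ideal gas in $\mathbb R^d$, $d\in\{2,3\}$, are
\begin{equation}\label{euler}
\begin{gathered}
\rho_t+\dv(\rho u)=0,\qquad (\rho u)_t+\dv(\rho u\otimes u)+\nabla p=0,\\
\Big(\frac{\rho|u|^2}2+\frac p{\ga-1}\Big)_t+\dv\Big(u\Big(\frac{\rho|u|^2}2+\frac{\ga p}{\ga-1}\Big)\Big)=0,
\end{gathered}
\end{equation}
and the sound speed is $c=\sqrt{\ga p/\rho}$. Guderley's shock has radius $R(t)=(-t)^{1/\la}$ for some $\la>1$. With $y=|x|/R(t)$, the state is $(\rho,u,p)=(1,0,0)$ for $y<1$, and
\begin{equation}\label{ansatz}
u=\frac{V(y)\,x}{-\la t},\qquad c=\frac{C(y)\,|x|}{-\la t},\qquad \rho=\bar\rho(y)\qquad\text{for }y>1.
\end{equation}
In the notation of \cite{JLS24}, with $m=d-1$, the profile solves
\begin{equation}\label{ode}
yV'=\frac{\mathsf G}{(1+V)^2-C^2},\qquad yC'=\frac{\mathsf F}{(1+V)^2-C^2},
\end{equation}
where $\mathsf G=C^2\big(dV+\frac{2(\la-1)}\ga\big)-V(1+V)(\la+V)$, $\mathsf F=C(C^2f_1-f_2)$, $f_1=1+\frac{\la-1}{\ga(1+V)}$ and
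\[
f_2=\Big(1+\frac{m(\ga-1)}2\Big)(1+V)^2-\frac{m(\ga-1)+(\la-1)(\ga-3)}2(1+V)+\frac{(\la-1)(\ga-1)}2 .
\]
Our main result, stated precisely in Theorem \ref{main}, is the following.

\begin{theorem}[Informal statement]
Let $d\in\{2,3\}$ and $\ga\in(1,3]$. Perturb Guderley's front and the flow behind it by a small, smooth, compatible perturbation with no symmetry, and let the gas ahead have a small pressure $p_0\ge0$. Then the data can be corrected, within a fixed finite-dimensional space of functions supported away from the front, so that the shock collapses to the origin at $t=0$. No other singularity forms earlier, and the rescaled flow converges to Guderley's profile.
\end{theorem}

We know of no earlier stability theorem for a shock implosion outside radial symmetry. The closest result is due to Cialdea \cite{Ci}, who proved nonlinear stability under radial perturbations for $d=3$ and $\ga\le\frac53$, allowing a small pressure ahead, with a computer-assisted step. The radial spectral problem goes back to Morawetz \cite{Mo}, and the formation of the radial shock from shock-free data is treated in \cite{CiSV}. For implosions without shocks, stability up to finite codimension was proved by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} in radial symmetry, and by Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} in general. See also \cite{ChSV} for stable non-isentropic implosions and \cite{CRS} for the instability of isentropic ones.

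The shock brings two new difficulties. First, the theory of multidimensional fronts \cite{Ma,Me} rests on the uniform Lopatinskii condition, and this condition \emph{fails} for Guderley's shock. At infinite Mach number the Lopatinskii determinant vanishes at glancing frequencies; the slow decay of ripples on a strong planar shock \cite{Fr} is a symptom of this. The weakly stable theory of \cite{Co} concerns non-glancing roots. A positive pressure ahead does not help, because the Mach number still diverges at the collapse. Second, sound waves of large angular wave number can graze the front, and one must show that they escape before the interaction with the shock amplifies them.

\subsection{The collapsing shock and the stability problem}

We take the profile from earlier work.

\begin{theorem}[\cite{JLS23,JLS24}]\label{jls}
Let $d\in\{2,3\}$ and $\ga\in(1,3]$. There are $\la>1$ and a smooth solution of \eqref{ode} on $[1,\infty)$ that starts from $\big(-\frac2{\ga+1},\frac{\sqrt{2\ga(\ga-1)}}{\ga+1}\big)$ and tends to $(0,0)$. Its trajectory is the graph of a positive, decreasing, analytic function $C(V)$. The flow \eqref{ansatz} extends smoothly to $\{t=0,\ x\ne0\}$. There $\rho$ is a positive constant, and $|u|$ and $c$ are positive multiples of $|x|^{1-\la}$.
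\end{theorem}

Fix such a profile. It has exactly one sonic point $y_s>1$, where $C=1+V$ (Lemma \ref{mono}). Put $\tau=-\log R$ and $X=x/R$, and measure velocities in units of $|\dot R|$ and pressures in units of $\dot R^2$, keeping the same letters. The unknown $U=(P,u,S)$, with $P=\ga^{-1}\log p$ and $S=P-\log\rho$, solves
\begin{equation}\label{sys}
DP+\dv u=-\tfrac{2(\la-1)}\ga,\qquad Du+c^2\nabla P=-(\la-1)u,\qquad DS=-\tfrac{2(\la-1)}\ga,
\end{equation}
where $D=\p_\tau+(X+u)\cdot\nabla$ and $c^2=\ga e^{(\ga-1)P+S}$. Guderley's flow is a steady state $\bar U$, with $\bar u=VX$ and $\bar c=C|X|$.

The gas ahead of the shock is in the physical state $(1,0,p_0)$. Its rescaled squared sound speed is $\mu=\ga\la^2p_0e^{-2(\la-1)\tau}$. The shock is
\[
\Gamma=\{X=(1+\psi(\tau,\theta))\theta:\ \theta\in\mathbb S^{d-1}\}.
\]
Let $\nu$ be its outward unit normal and $\sigma=(1+\psi-\p_\tau\psi)\,\theta\cdot\nu$ its inward speed. With $\beta=\frac2{\ga+1}$, the Rankine--Hugoniot conditions read
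\begin{equation}\label{RH}
u=-\sfu\nu,\qquad p=\frac\mu\ga+\beta(\sigma^2-\mu),\qquad \rho=\frac\sigma w,\qquad\text{where }\ \sfu=\beta\Big(\sigma-\frac\mu\sigma\Big),\quad w=\sigma-\sfu .
\end{equation}
They imply $\beta(c^2-w^2)=w\sfu$.

Let $h=(y_s-1)/5$, and let $\chi_0(y)$ be smooth, equal to $1$ near $y=1$ and zero for $y\ge1+h$. From now on $y\ge1$ is the coordinate defined by $X=(y+\chi_0(y)\psi)\theta$, so that $\Gamma=\{y=1\}$. We set $\tU(\tau,y,\theta)=U(\tau,X)-\bar U(y\theta)$. We fix $y_1>y_s$, large in terms of the profile. All characteristics leave the region $y\le y_1$ through $y=y_1$.

Smooth data $(\tU_0,\psi_0)$ at $\tau=0$, that is at $t=-1$, are \emph{compatible} if they extend to a formal power series in $\tau$ that solves \eqref{sys} and \eqref{RH}. Since $\Gamma$ is non-characteristic, one may choose any formal front $\psi$ close to $0$. It determines the Taylor series of $\tU_0$ at $y=1$, and $\tU_0$ is otherwise free.

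\begin{theorem}\label{main}
Let $d\in\{2,3\}$, $\ga\in(1,3]$ and $k\ge1$. There are $\delta,\varepsilon_0>0$, an integer $k_1$ and a finite-dimensional space $\mathcal X\subset C_c^\infty((1,y_1)\times\mathbb S^{d-1};\mathbb R^{d+2})$ with the following property. Let $p_0\ge0$, and let $(\tU_0,\psi_0)$ be compatible data with $\tU_0=0$ for $y\ge y_1$ and
\[
\varepsilon:=\|\tU_0\|_{C^{k_1}}+\|\psi_0\|_{C^{k_1}}+p_0\le\varepsilon_0 .
\]
Then there is $\xi\in\mathcal X$ with $\|\xi\|\lesssim\varepsilon$ such that the following hold for the data $(\tU_0+\xi,\psi_0)$.
\begin{itemize}
\item[(i)] They launch a solution of \eqref{euler} on $\mathbb R^d\times[-1,0)$ with a single admissible shock. The solution equals $(1,0,p_0)$ ahead of the shock and is $C^k$ behind it.
\item[(ii)] For all $\tau\ge0$, we have $\|\tU(\tau)\|_{C^k(1\le y\le y_1)}+\|\psi(\tau)\|_{C^k}\lesssim\varepsilon e^{-\delta\tau}$. In particular the shock reaches the origin at $t=0$, and the pressure behind it grows like $(-t)^{2/\la-2}$.
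\item[(iii)] The solution extends to $\{t=0,\ x\neq0\}$. There $\rho$, $u$ and $c$ equal Guderley's values up to a relative error $O(\varepsilon|x|^\delta)$.
\end{itemize}
\end{theorem}

A \emph{mode} is a smooth solution, proportional to $e^{s\tau}$, of the linearisation of \eqref{sys}--\eqref{RH} at $(\bar U,0)$, with $\mu=0$, on $1\le y\le y_1$.

\begin{theorem}\label{spec}
For every $A>0$, the modes with $\re s\ge-A$ span a finite-dimensional space. In particular, all modes of sufficiently large angular degree decay.
\end{theorem}

\begin{remark}
The correction does not move the front. Thus every small smooth deformation of a sphere is the initial position of a shock that focuses to a point. The dimension of $\mathcal X$ is the number of eigenvalues with $\re s\ge0$, counted with multiplicity. These include $s=0,1,\la$, which come from scaling and from translations in space and time.
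\end{remark}

\begin{remark}
As in \cite{MRRS,CGSS}, we do not count the unstable modes and we do not claim that $\xi$ is unique. The solution with the corrected data is unique among single-shock solutions if $p_0>0$. If $p_0=0$ we obtain it as a limit. We do not treat the reflection after the collapse.
\end{remark}

The proof has three steps. In Sections \ref{s2}--\ref{s4} we bound $n$ derivatives of the solution, uniformly in the Mach number, with a growth rate $e^{\Theta_0\tau}$ that \emph{does not depend on $n$}. Following Blokhin's method \cite{BT}, we use the wave equation for the pressure and its second-order boundary condition. That condition factors into two dissipative ones, of which one tends to the Neumann condition as the Mach number diverges. Neumann traces lose regularity \cite{Ta}, and the shock passes this loss to the entropy and the vorticity. We therefore give the pressure one more derivative than the other unknowns, and remove the rough source terms with one material derivative. Away from the front, repeated material derivatives produce damping. This is a form of the repulsivity of \cite{MRRS,CGSS} and of the red-shift effect \cite{DR}.

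In Section \ref{s5} we prove a resolvent bound at high frequency, and with it Theorem \ref{spec}. Grazing waves are handled by a rescaling to Airy's equation, as in the theory of diffraction by a convex body.

In Section \ref{s6} we interpolate between linear decay in $L^2$ and the high-order bound, and select $\xi$ by the Brouwer argument of \cite{MRRS}.

All the signs that we need come from the following property of the profile.

\begin{lemma}\label{mono}
For all $y\ge1$ we have $V'(y)>0$ and $C'(y)<0$.
\end{lemma}
\begin{proof}
See Appendix \ref{appA}.
\end{proof}

\section{The equations at the shock}\label{s2}

\subsection{Conventions}

We work on $1\le y\le y_1$, and call $1\le y\le1+4h$ the \emph{collar}. Fix $y_2\in(y_s,y_1)$ and a non-increasing cutoff $\chi(y)$ equal to $1$ for $y\le y_2$ and to $0$ near $y_1$. Fix also $A\ge1$.

The letter $Z$ denotes $\p_\tau$ or a generator of rotations, acting in the coordinates $(\tau,y,\theta)$ and as a Lie derivative on $u$. The letter $\p$ denotes $Z$ or $\p_y$, and $\p^j$ denotes any product of $j$ such fields. The operators $\nabla$, $\Delta$ and $D$ refer to the variable $X$. We write
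\[
\bv=(\tU,\psi,Z\psi,\mu),
\]
with the last three entries regarded as constant in $y$.

In Sections \ref{s2}--\ref{s4}, $n$ is a large integer, and we consider a smooth solution on $0\le\tau\le\tau_1$ with
\begin{equation}\label{H}
\sup|\p^{\le10}\bv|\le\eta,\qquad \cD:=\sup_{\tau=0}|\p^{\le n+4}\bv|\le\eta,
\end{equation}
where $\eta$ is small in terms of $n$. For a parameter $\Theta\ge-A$, let $\|f\|$ and $|f|_0$ be the $L^2$ norms of $e^{-\Theta\tau}f$ on the space-time domain and on $\Gamma$. Let $\|f\|_j$ and $|f|_j$ be the same norms of $\p^{\le j}f$. Our two main quantities are
\[
\cN=\|\chi\p^{n+1}\tP\|,\qquad \cL=\|\bv\|_n+\cD .
\]
The constant $C_0$ is independent of $n$ and $\Theta$. The constant $C_n$ and the constants in $\lesssim$ may depend on them. None depends on $\tau_1$ or $p_0$.

All expressions below are polynomials in the derivatives of $\bv$, with coefficients smooth in $(y,\theta,\bv)$. We write $O(f)$ for a linear combination of the quantities $f$ whose coefficients, with four derivatives, are bounded by $C_0$. We write $O_\eta(f)$ if the bound is $C_n\eta$ instead. Finally, $\cR_j$ denotes any finite sum of terms
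\[
b(y,\theta,\bv)\,\p^{i_1}\bv\cdots\p^{i_r}\bv,\qquad r\ge1,\quad\max i_l\le j,\quad\textstyle\sum i_l\le j+6 .
\]
Derivatives of $\mu$ are multiples of $\mu$ and count as terms of order zero. We have $\p\cR_j\subset\cR_{j+1}$ and
\begin{equation}\label{moser}
\|\cR_j\|\lesssim\|\bv\|_j+\cD\qquad(j\le n).
\end{equation}
This is clear for terms with at most one factor of order above $10$. For the others, extend $\bv$ to $-1\le\tau\le0$ by its Taylor polynomial of degree $n+2$, and apply the Gagliardo--Nirenberg inequality on time slabs of unit length. We use the same extension whenever we interpolate.

\subsection{The boundary condition for the pressure}

Put $\Box=D^2-c^2\Delta$. From \eqref{sys},
\begin{equation}\label{wave}
\Box P=\nabla c^2\cdot\nabla P+\la\dv u+\p_iu^j\p_ju^i .
\end{equation}
Extend $\nu$ and $w$ off $\Gamma$ by $\nu=\nabla y/|\nabla y|$ and $w=Dy/|\nabla y|$. Then $w>0$ everywhere, $w<c$ in the collar, and $w>c$ for $y\ge y_2$. Define $a^2=c^2-w^2$, $\p_\nu=\nu\cdot\nabla$, $\Delta'=\Delta-\nu^i\nu^j\p_i\p_j$ and
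\[
T=D-w\p_\nu,\qquad N=c^2\p_\nu-wD=a^2\p_\nu-wT,\qquad D'=c^2T-wN,\qquad E=T^2+w^2\Delta'.
\]
The field $T$ is tangent to the level sets of $y$. Modulo first-order operators,
\begin{equation}\label{symb}
\Box\equiv T^2+2wT\p_\nu-a^2\p_\nu^2-c^2\Delta',\qquad a^2\Box\equiv c^2(T^2-a^2\Delta')-N^2,\qquad DD'\equiv c^2E+w^2\Box .
\end{equation}

\begin{lemma}\label{bc}
Define $0\le b_1<b_2$ by $b_1+b_2=2w$ and $b_1b_2=c^2\mu/\sigma^2$, and let $B=(N-b_1T)(N-b_2T)$. On $\Gamma$, $BP$ is a smooth, rotation-invariant function of $(\theta,\bv,\p\bv)$.
\end{lemma}

\begin{proof}
Let $H=\dv_\Gamma\nu$. On $\Gamma$ we have $\dv u=-\sfu H+\nu\cdot\p_\nu u$ and $\nu\cdot Du=-T\sfu+w\,\nu\cdot\p_\nu u$. Eliminating $\nu\cdot\p_\nu u$ from \eqref{sys} gives
\begin{equation}\label{NP}
NP=T\sfu-w\sfu H+(\la-1)(\sfu+2w/\ga).
\end{equation}
We apply $T$ and discard functions of $(\theta,\bv,\p\bv)$. Since $T=\p_\tau+(X-\sigma\nu)\cdot\nabla$ on $\Gamma$, we have $T\nu=\nabla_\Gamma\sigma$, so $TH\equiv\Delta_\Gamma\sigma$. By \eqref{RH}, $\sigma$ and $\sfu$ are functions of $(P,\mu)$, with
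\[
\frac{\p\sigma}{\p P}=\frac{c^2}{2\beta w},\qquad\frac{\p\sfu}{\p\sigma}=\beta\Big(1+\frac\mu{\sigma^2}\Big),\qquad w\sfu=\beta a^2 .
\]
Hence $2wTNP\equiv c^2(1+\mu/\sigma^2)T^2P-c^2a^2\Delta'P$. By \eqref{wave} and \eqref{symb}, this says $N^2P-2wTNP+c^2\mu\sigma^{-2}T^2P\equiv0$.
\end{proof}

When $\mu=0$ we get $B\equiv N(N-2wT)$. The Neumann factor $N$ is the reason why the uniform Lopatinskii condition fails.

The next lemma says that, on the shock, the pressure controls everything else.

\begin{lemma}\label{front}
Let $|\alpha|=n-3$. On $\Gamma$,
\[
\p^3Z^\alpha\bv=\mathcal S_\tau\big(\p^3Z^\alpha\tP,\ \cR_{n-1}\big),
\]
where $\mathcal S_\tau$ is a linear operator acting on functions of $\theta$. The norms of $\mathcal S_\tau$ on $L^2(\mathbb S^{d-1})$ and $H^1(\mathbb S^{d-1})$, and of $\p_\tau\mathcal S_\tau$ on $L^2(\mathbb S^{d-1})$, are at most $C_0$. Moreover $|\bv|_n\lesssim|\tP|_n+|\cR_{n-1}|_0$.
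\end{lemma}

\begin{proof}
The pressure condition in \eqref{RH} expresses $\p_\tau\psi$ through $P$, $\mu$, $\psi$ and $|\nabla_\theta\psi|^2$. Equation \eqref{NP} expresses $H$ through $\bv$ and $\p P$. Differentiating these two relations,
\[
\p_\tau Z^3Z^\alpha\psi,\ \ \Delta_\theta Z^2Z^\alpha\psi\ =\ O(\p^3Z^\alpha\tP)+O_\eta(Z^4Z^\alpha\psi)+\cR_{n-1}.
\]
If $\Omega,\Omega'$ are rotation fields, then $\Omega\Omega'(1-\Delta_\theta)^{-1}$ is bounded on $L^2$ and $H^1$. A Neumann series now gives the formula for $Z^4Z^\alpha\psi$.

Tangential derivatives of $\tU$ are expressed through those of $\psi$ by \eqref{RH}. Normal derivatives are expressed through tangential ones by \eqref{sys}, because $w$ and $w\pm c$ do not vanish on $\Gamma$. This proves the formula, and the estimate follows from it.
\end{proof}

We also record the energy identity for the multipliers $M\in\{D,T\}$:
\begin{equation}\label{en}
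\Box q\,Mq=\dv_{\tau,X}J_M+O(\p q\,\p q),\qquad J_M=(Dq)(Mq)D-c^2(Mq)\nabla q-\tfrac12\big(|Dq|^2-c^2|\nabla q|^2\big)M .
\end{equation}
The time component $J^0_M[q]$ is comparable to $|\p q|^2$. This holds everywhere for $M=D$, and in the collar for $M=T$. The fluxes through a level set of $y$, towards increasing $y$, are
\begin{equation}\label{flux}
\Phi_T[q]=-Nq\,Tq,\qquad \Phi_D[q]=\tfrac w2\big(|Dq|^2+c^2|\nabla q|^2\big)-c^2Dq\,\p_\nu q .
\end{equation}
In particular $\Phi_D\ge0$ on the support of $\chi'$.

\section{Estimates behind the shock}\label{s3}

We first show that $\cL$ is of lower order than $\cN$.

\begin{lemma}\label{transport}
We have
\begin{equation}\label{tr1}
\cL\lesssim\|\tP\|_{n;\,y\le y_2}+|\bv|_n+\|\bv\|_{n-1}+\cD .
\end{equation}
Consequently, for every $\vartheta>0$,
\begin{equation}\label{tr2}
\cL\le\vartheta\cN+C_{n,\vartheta}\big(\|(\tU,\psi,\mu)\|+\cD\big).
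\end{equation}
\end{lemma}

\begin{proof}
System \eqref{sys} is symmetric hyperbolic with energy density $P^2+c^{-2}|u|^2+S^2$. Its flux in the $y$ direction is the quadratic form $w(P^2+c^{-2}|u|^2+S^2)+2Pu\cdot\nu$. For some $c_0>0$, this form is at least
\begin{equation}\label{coer}
c_0|U|^2-C_0\mathbf 1_{y\le y_2}P^2 .
\end{equation}
The function $\p^n\tU$ solves the same principal system, with a source bounded by $C_n|\p^n\bv|+|\cR_{n-1}|$. Perform the energy estimate with the weight $e^{-2\Theta\tau-Ky}$. The terms at $y=y_1$ and $\tau=\tau_1$ have the good sign. Differentiating $e^{-Ky}$ produces $K$ times the flux. For $K$ large in terms of $n$ and $\Theta$, this absorbs all terms quadratic in $\p^n\tU$, at the price of the second term in \eqref{coer}. The components $\psi$, $Z\psi$ and $\mu$ of $\bv$ are controlled by $|\bv|_n$. This gives \eqref{tr1}.

Now use Lemma \ref{front} and the trace inequality $|f|_0^2\lesssim\|f\|(\|f\|+\|\p_yf\|)$ in the collar. Then \eqref{tr2} follows from \eqref{moser} and interpolation.
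\end{proof}

Material derivatives of the pressure are damped. The relevant tensor is
\[
\mathcal K=\operatorname{sym}\nabla(X+u)-(D\log c)\,\mathrm{Id}.
\]
On the profile, $X+\bar u=(1+V)X$ and $D\log\bar c=(1+V)(1+yC'/C)$. Therefore
\begin{equation}\label{K}
\bar{\mathcal K}=-(1+V)\frac{yC'}C\,\mathrm{Id}+yV'\,\theta\otimes\theta ,
\end{equation}
which is positive definite by Lemma \ref{mono}. So is $\mathcal K$, for small $\eta$.

\begin{lemma}\label{damp}
Let $n$ be large in terms of $A$. Let $\zeta(y)\le\chi(y)$ be a nonnegative cutoff that vanishes for $y\le1+h$ and equals $\chi$ for $y\ge1+2h$. Then
\[
\|\zeta\p^{n+1}\tP\|^2\lesssim\|\tP\|^2_{n+1;\,\mathrm{collar}}+\eta^2\cN^2+\cN\cL+\cL^2 .
\]
\end{lemma}

\begin{proof}
On the support of $\zeta$ we have $X=y\theta$. Let $\varphi_j=D^j\tP$. By \eqref{wave}, $\Box\tP$ is a function of $(X,\tU,\p\tU)$ that vanishes with $(\tU,\p\tU)$. Hence
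\begin{equation}\label{low}
\varphi_{j+2}-c^2\Delta\varphi_j=\cR_{j+1}\qquad(j\le n-1).
\end{equation}
For $j=n$ we need the top-order terms. By \eqref{sys}, $D^n\tilde u=-c^2\nabla\varphi_{n-1}+\cR_{n-1}$ and $D^n\tilde S=\cR_{n-1}$. Also
\[
[D,c^2\Delta]=-2c^2\mathcal K^{ij}\p_i\p_j-c^2\Delta u\cdot\nabla .
\]
Thus
\begin{equation}\label{top}
\Box\varphi_n+2n\,c^2\mathcal K^{ij}\p_i\p_j\varphi_{n-1}=O(\p\varphi_n,\nabla^2\varphi_{n-1})+O_\eta(\p^{n+1}\tP)+\cR_n .
\end{equation}
The $O_\eta$ term comes from $D^{n-1}\Delta\tilde u\cdot\nabla\tP$, in which one $D$ converts $\tilde u$ into $\nabla\tP$.

Multiply \eqref{top} by $e^{-2\Theta\tau}\zeta^2D\varphi_n$ and use \eqref{en}. In the damping term substitute $D\varphi_n=c^2\Delta\varphi_{n-1}+\cR_n$, and integrate by parts twice in $X$. Up to $C_n(\cN\cL+\cL^2)$, that term becomes
\[
2n\iint e^{-2\Theta\tau}\zeta^2c^4\mathcal K^{ij}\p_i\p_l\varphi_{n-1}\,\p_j\p_l\varphi_{n-1}\ \ge\ \frac n{C_0}\|\zeta\nabla^2\varphi_{n-1}\|^2 .
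\]
It also controls $\|\zeta D\varphi_n\|^2$, by \eqref{low}.

Multiplying \eqref{top} by $e^{-2\Theta\tau}\zeta^2\varphi_n$ shows that $\|\zeta c\nabla\varphi_n\|^2=\|\zeta D\varphi_n\|^2$, up to the same error and a term $\int\zeta^2\varphi_nD\varphi_n$ at time $\tau_1$. The last term is absorbed by the energy at time $\tau_1$, because $e^{-2\Theta\tau_1}\int\zeta^2\varphi_n^2(\tau_1)\lesssim\cN\cL+\cL^2$.

The undamped terms are at most $C_0(1+A)\|\zeta(\p\varphi_n,\nabla^2\varphi_{n-1})\|^2$, so they are absorbed for large $n$. The derivative of $\zeta$ contributes a good sign where $y\ge y_2$, and the collar term otherwise. This bounds $\|\zeta\p\varphi_n\|^2$ as claimed.

Finally, \eqref{low} and the interior estimate for $\Delta$ bound $\zeta\nabla^{n+1-j}\varphi_j$ for $j=n-1,\dots,0$ in turn. Since $\p_\tau=D-(X+u)\cdot\nabla$, these quantities control $\zeta\p^{n+1}\tP$.
\end{proof}

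\section{The high-order estimate}\label{s4}

We now estimate the pressure up to the shock. The energy will be built on $DD'\varphi$, so we first show how to recover $\varphi$ from it.

\begin{lemma}\label{ell}
Let $\varphi$ be smooth and zero for $y\ge1+3h$, and let $g$ be an extension of $B\varphi|_\Gamma$. At each fixed time, with $L^2$ norms over the collar,
\[
\|\p^4\varphi\|_{L^2}\le C_0\big(\|\p^{\le2}E\varphi\|_{L^2}+\|\p^{\le2}\Box\varphi\|_{L^2}+\|\p^{\le2}g\|_{L^2}+\|\p^{\le3}\varphi\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}
Put $\varphi_0=\varphi$ and $\varphi_1=T\varphi$. In $\Box\varphi$, $T\Box\varphi$, $B\varphi$ and $TB\varphi$, replace $T^2$ by $E-w^2\Delta'$. We obtain a boundary value problem in space, with principal part
\[
\begin{aligned}
-\big(a^2\p_\nu^2+(c^2+w^2)\Delta'\big)\varphi_0+2w\p_\nu\varphi_1&\in H^2,\\
-\big(a^2\p_\nu^2+(c^2+w^2)\Delta'\big)\varphi_1-2w^3\Delta'\p_\nu\varphi_0&\in H^1,
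\end{aligned}
\]
and with two boundary conditions whose data lie in $H^{3/2}$ and $H^{1/2}$. All the data are bounded by the right side of the claimed inequality.

At normal frequency $\xi$ and tangential frequency $k$, the determinant of the system is
\[
\big(a^2\xi^2+(c^2+w^2)|k|^2\big)^2+4w^4\xi^2|k|^2>0 .
\]
So the system is elliptic in the sense of Douglis and Nirenberg. We check the complementing condition on the profile; it is an open condition. Freeze the coefficients and fix $k\ne0$. The map $T:(\varphi_0,\varphi_1)\mapsto(\varphi_1,w^2|k|^2\varphi_0)$ acts on the solutions of the homogeneous problem, so we may assume $T=\pm w|k|$. By \eqref{symb}, $N^2=c^4|k|^2$. Since $a^2\p_\nu=N+wT$, the decaying solution has $N=-c^2|k|$. On it,
\[
B=N(N-2wT)=c^2|k|^2(c^2\pm2w^2)\ne0,
\]
because $c^2=\frac{2\ga}{\ga-1}w^2>2w^2$ on Guderley's shock.

The estimate of Agmon, Douglis and Nirenberg \cite[Theorem 10.5]{ADN} therefore bounds $(\varphi_0,\varphi_1)$ in $H^4\times H^3$. The remaining time derivatives follow from $T^2\varphi=E\varphi-w^2\Delta'\varphi$.
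\end{proof}

\begin{proposition}\label{tan}
There is $\Theta_0>0$, independent of $n$, such that for $\Theta=\Theta_0$ and $|\alpha|=n-3$,
\[
\|\chi\p^4Z^\alpha\tP\|^2\lesssim\eta^2\cN^2+\cN\cL+\cL^2 .
\]
\end{proposition}

\begin{proof}
Let $\p_r=\theta\cdot\nabla$, and let $\varphi=Z^\alpha\tP-\chi_0(Z^\alpha\psi)\p_rP$ be Alinhac's good unknown \cite{Al}. Then $\p^4\varphi=\p^4Z^\alpha\tP+\cR_n$. We write $\mathcal M$ for any expression $O(\p^4\varphi)+O_\eta(\p^{n+1}\tP)+\cR_n$. Thus
\begin{equation}\label{M}
\|\chi\mathcal M\|\le C_0\|\chi\p^4\varphi\|+C_n(\eta\cN+\cL).
\end{equation}

\emph{Step 1: the equations for $\varphi$.} In the coordinates $(\tau,y,\theta)$, equation \eqref{wave} and the relation of Lemma \ref{bc} are invariant under rotations and, apart from $\mu$, under translations in $\tau$. These symmetries fix $\bar U$. Applying $Z^\alpha$ to either relation therefore gives its linearisation at $(U,\psi)$, evaluated on $(Z^\alpha\tU,Z^\alpha\psi)$, plus a remainder. Each term of the remainder contains $\mu$, or at least two factors that are derivatives of $Z^{\alpha'}(\tU,\psi)$ with $1\le|\alpha'|\le n-4$.

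In the interior, the linearisation is the one in the variables $(\tau,X)$, evaluated on $Z^\alpha\tU-\chi_0(Z^\alpha\psi)\p_rU$. In particular $\p^2Z^\alpha\psi$ does not appear there. Hence
\begin{align}
F:=\Box\varphi&=O(\p Z^\alpha\tU)+O_\eta(\p^{n-2}\tP)+\cR_{n-3},\label{F}\\
G:=B\varphi|_\Gamma&=O(\p Z^\alpha\bv)+O_\eta(\p^{n-2}\tP)+\cR_{n-3}.\label{G}
\end{align}
Both belong to $\cR_{n-2}$. We cannot afford three arbitrary derivatives of $F$. However, \eqref{sys} gives $DZ^\alpha\tU=O(\p Z^\alpha\tP)+\cR_{n-3}$, and so
\begin{equation}\label{DF}
\p^2DF=\mathcal M .
\end{equation}

\emph{Step 2: two dissipative boundary problems.} Let $\zeta_0(y)$ equal $1$ for $y\le1+2h$ and $0$ for $y\ge1+3h$. Set
\[
\phi=DD'(\zeta_0\varphi),\qquad q_1=(N-b_2T)\phi,\qquad q_2=(N-b_1T)\phi,\qquad q_3=\p^2D\big((1-\zeta_0)\varphi\big).
\]
Here $q_3$ stands for finitely many functions. Each $q_j$ is a third derivative of $\varphi$ containing the factor $D$. By \eqref{DF}, $\Box q_j=\mathcal M$.

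The principal part of $E$ is tangential to $\Gamma$. By the last identity in \eqref{symb}, for $j=1,2$ we have on $\Gamma$
\[
(N-b_jT)q_j=O(Z^{\le2}G,\ \p^{\le2}F,\ \p^{\le3}\varphi)=O(\p^3Z^\alpha\bv)+O_\eta(\p^n\tP)+\cR_{n-1}.
\]
Substitute for $\p^3Z^\alpha\bv$ from Lemma \ref{front}. The resulting formula contains only $\p^3Z^\alpha\tP$, $O_\eta(\p^n\tP)$ and $\cR_{n-1}$. Evaluate the same formula on each level set of $y$ and multiply by $\zeta_0$. This defines an extension $g_j$ of $(N-b_jT)q_j|_\Gamma$ with
\begin{equation}\label{g}
\|g_j\|\lesssim\cL,\qquad\|\p g_j\|\le C_0\|\chi\p^4\varphi\|+C_n(\eta\cN+\cL).
\end{equation}

\emph{Step 3: coercivity.} Define
\[
\mathcal E(\tau)=\int\big(J_T^0[q_1]+J_T^0[q_2]+\chi^2J_D^0[q_3]\big)\,dX .
\]
We claim that, at each time,
\begin{equation}\label{coercive}
\|\chi\p^4\varphi\|_{L^2}^2\le C_0\mathcal E+\|\cR_n\|^2_{L^2}.
\end{equation}
Since $b_2-b_1$ is bounded below, $\mathcal E$ controls $\p T\phi$ and $\p N\phi$, and hence $\p D\phi$ and $\p\p_\nu\phi$. As $\Box\phi=\cR_n$, it also controls $\Delta\phi$. The elliptic estimate for the Neumann problem then controls $\p^2\phi$. By \eqref{symb} and \eqref{F}, we obtain $\p^2E(\zeta_0\varphi)$. Lemma \ref{ell}, with the extension of $G$ given by \eqref{G}, now bounds $\p^4(\zeta_0\varphi)$.

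For $\varphi'=(1-\zeta_0)\varphi$, the energy controls $\chi\p^3D\varphi'$. It then controls $\chi\nabla^4\varphi'$ through $c^2\Delta\varphi'=D^2\varphi'-\Box\varphi'$. This proves \eqref{coercive}.

\emph{Step 4: the energy inequality.} Use \eqref{en} with the weight $e^{-2\Theta\tau}$. The cutoff $\chi$ contributes a good sign. For $j=1,2$, the flux entering through the shock is
\[
\Phi_T[q_j]=-b_j|Tq_j|^2-g_jTq_j\le-g_jTq_j .
\]
We have no control of the trace of $Tq_j$, so we move this term into the interior. Absorb the area element into $g_j$, and recall that $T$ is tangent to the level sets of $y$. Then
\[
\int_{y=1}g_jTq_j\,d\theta=-\iint\p_y(g_jTq_j)=\iint\big(Tg_j\,\p_yq_j-\p_yg_j\,Tq_j+O(g_j\p q_j)\big)-\frac d{d\tau}\iint g_j\p_yq_j .
\]
The contribution at $\tau=\tau_1$ is at most $\frac14e^{-2\Theta\tau_1}\mathcal E(\tau_1)+C_n(\cN\cL+\cL^2)$, because
\[
e^{-2\Theta\tau_1}\|g_j(\tau_1)\|^2_{L^2}\lesssim\cD^2+\|g_j\|\,\|\p g_j\| .
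\]
Combining this with \eqref{M}, \eqref{g} and \eqref{coercive}, we find
\[
(2\Theta-C_0)\int_0^{\tau_1}e^{-2\Theta\tau}\mathcal E\,d\tau\le C_n(\eta^2\cN^2+\cN\cL+\cL^2).
\]
Take $\Theta_0=C_0$ and apply \eqref{coercive} once more.
\end{proof}

\begin{theorem}\label{high}
Let $\Theta=\Theta_0$, and let $n$ be large. Under the assumption \eqref{H}, with $\eta$ small in terms of $n$,
\[
\cN+\cL\lesssim\cD+\|(\tU,\psi,\mu)\| .
\]
\end{theorem}

\begin{proof}
In the collar, \eqref{wave} gives $\p_y^2\tP=O(Z\p\tP)+\cR_1$. So Proposition \ref{tan} bounds $\|\tP\|^2_{n+1;\,\mathrm{collar}}$. Together with Lemma \ref{damp}, this gives $\cN^2\lesssim\eta^2\cN^2+\cN\cL+\cL^2$. Hence $\cN\lesssim\cL$, and we conclude by \eqref{tr2}.
\end{proof}

\begin{remark}\label{lin}
Consider the problem linearised at $(\bar U,0)$ with $\mu=0$, and put $W=\tU-\chi_0\psi\,\p_y\bar U$. Then $W$ solves the linearisation of \eqref{sys} in the variables $(\tau,X)$ on all of $y\ge1$. The proofs above apply to it, with $W$ in place of $\tU$ and without the $O_\eta$ terms. Source terms contribute norms of at most $n+4$ of their derivatives.

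We may also run the proof of Lemma \ref{damp} with $\zeta=\chi$, keeping the terms on $\Gamma$. The energy identity produces the flux $\Phi_D[D^nW_P]$. Every other integration by parts produces a product of derivatives of orders $n$ and $n+1$. Thus
\begin{equation}\label{dampb}
\cN^2\lesssim\Big(\int_\Gamma e^{-2\Theta\tau}\Phi_D[D^nW_P]\Big)_++|W|_n|W|_{n+1}+\cN\cL+\cL^2 .
\end{equation}
\end{remark}

\section{The linearised problem}\label{s5}

Let $z=(W,\psi)$. The pressure condition in \eqref{RH} linearises to
\begin{equation}\label{psi}
\p_\tau\psi=\psi-\tfrac\ga2\big(W_P+\psi\,\p_y\bar P\big)\big|_{y=1}.
\end{equation}
After substituting this, the other conditions express $(W_u,W_S)|_{y=1}$ through $W_P$, $\psi$ and $\nabla_\theta\psi$. We write the linear problem as
\[
\p_\tau z=\cA z,\qquad\cC z=0,
\]
where $\cC z$ is the difference between $(W_u,W_S)|_{y=1}$ and that expression.

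Fix $n$ as in Sections \ref{s3}--\ref{s4}, and let $\cH=H^{k_*}\times H^{k_*}$ with $k_*\ge n+8$ large. The problem splits orthogonally over an orthonormal basis of spherical harmonics $Y$. In the subspace $\cH_Y$, the scalar components and the radial velocity are multiples of $Y$. The tangential velocity is a combination of $\nabla_\theta Y$ and, if $d=3$, of $\theta\times\nabla_\theta Y$. We write $-\Delta_\theta Y=\sfk^2Y$ and $\La=|s|+\sfk$. On $\cH_Y$, the domain of $\cA$ is $\{z:\cA z\in\cH_Y,\ \cC z=0\}$.

\subsection{High frequencies}

\begin{proposition}\label{res}
There are $\La_0$ and $K$ such that, whenever $\re s\ge-A$ and $\La\ge\La_0$,
\[
\|z\|_{L^2}\le\La^K\|(s-\cA)z\|_{\cH}
\]
for every $z$ in the domain of $\cA$ in $\cH_Y$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence with $\La\to\infty$ and $\|z\|_{L^2}=1$, along which $\|(s-\cA)z\|_\cH$ is smaller than every power of $\La$. We apply Remark \ref{lin} to $e^{s\tau}z$. The source terms are negligible in all the estimates below, and we omit them. We pass to subsequences freely.

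If $\re s\ge\Theta_0+1$, apply Theorem \ref{high} on $(-\tau_1,0)$ and let $\tau_1\to\infty$. This gives $\La^n\lesssim1$, which is false.

So assume $-A\le\re s\le\Theta_0+1$. Write $s=\Theta+i\omega$; by conjugation we may take $\omega\ge0$. With this $\Theta$, all weighted integrands are independent of $\tau$. Dividing by $\tau_1\to\infty$ removes the initial terms, and our norms become norms at a fixed time. Now $w=y(1+V)$, $c=yC$ and $T=s$.

Let $\sfa=\La|\psi|$ and $\sfb=\La^{-n-1}\cN$. These measure the amplitude on the shock and the amplitude of the pressure in the interior. The boundary conditions give $|W|_j\lesssim\La^j\sfa$ for $j\le n+1$. By \eqref{tr1},
\begin{equation}\label{ab}
\cL\lesssim\La^n(\sfa+\sfb),\qquad1\lesssim\sfa+\sfb,\qquad\|W\|_{L^2}\lesssim\sfa+\sfb,\qquad\|\chi W_P\|_{L^2}\lesssim\sfb .
\end{equation}

\emph{Step 1: the flux through the shock.} Evaluate all coefficients at $y=1$. Put $\kappa^2=c^2(\omega^2-a^2\sfk^2)$ and $\psi_*=-\beta\psi/c^2$. Linearising \eqref{RH} and \eqref{NP}, and using $\ga/2=c^2/(2\beta w)$, we get
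\begin{equation}\label{traces}
W_P=2iw\omega\psi_*+O(|\psi|),\qquad NW_P=-\kappa^2\psi_*+O(\La|\psi|)\qquad\text{at }y=1 .
\end{equation}
Up to an error $O(\La^{2n+1}\sfa^2)$, the flux in \eqref{dampb} is that of the constant-coefficient wave with the leading Cauchy data in \eqref{traces}. It is therefore $|\psi_*|^2$ times a polynomial in $(\omega,\kappa^2)$.

To identify this polynomial, suppose $\kappa>0$. The wave is then a sum of two plane waves. On them $N=\pm i\kappa$ and $D=i(c^2\omega\pm w\kappa)/a^2$, and their amplitudes are $i(w\omega\pm\frac\kappa2)\psi_*$. The flux does not depend on $y$, so it has no cross terms. The polynomial is thus
\[
a^{-4n-2}\kappa\Big[(c^2\omega-w\kappa)^{2n+1}\big(w\omega-\tfrac\kappa2\big)^2-(c^2\omega+w\kappa)^{2n+1}\big(w\omega+\tfrac\kappa2\big)^2\Big].
\]
It is nonpositive when $\kappa^2\ge0$. It is also divisible by $\kappa^2$ and homogeneous of degree $2n+4$ in $(\omega,\kappa)$. So \eqref{dampb} and \eqref{ab} give
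\begin{equation}\label{key}
\sfb^2\lesssim\big(\La^{-1}+\La^{-2}(\kappa^2)_-\big)\sfa^2 .
\end{equation}
In particular $\sfb\lesssim\sfa$ and $\sfa\gtrsim1$. It remains to show that a wave cannot be this concentrated at the shock.

\emph{Step 2: a scalar equation.} In the collar, set $f(y)=\exp\big(-i\omega\int_1^yw/a^2\big)W_P(y)$. There the system gives $|W'|\lesssim\La|W|$. By \eqref{wave} and \eqref{symb},
\begin{equation}\label{scalar}
f''+Qf=r,\qquad Q=\frac{c^2}{a^4}\Big(\omega^2-\frac{a^2}{y^2}\sfk^2\Big),\qquad|r|\lesssim\La|W| .
\end{equation}
At $y=1$ we have $a^4Q=\kappa^2$, and $(f,a^2f')$ is given by the right sides of \eqref{traces}. By Lemma \ref{mono}, the function $a^2/y^2=C^2-(1+V)^2$ has negative derivative. This says that grazing rays bend away from the shock. We distinguish two cases.

\emph{Case I: $\La^{-4/3}Q(1)\to-\infty$.} Let $\sfm=\sqrt{-Q(1)}$, so that $\sfm\gg\La^{2/3}$. By \eqref{key}, $\sfb\lesssim\sfm\sfa/\La$. Test \eqref{scalar} against $e^{-\sfm(y-1)}$, and use $|Q(y)-Q(1)|\lesssim\La^2(y-1)$. Up to exponentially small terms,
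\[
|f'(1)+\sfm f(1)|\lesssim\La^2\sfm^{-3/2}\sfb+\La\sfm^{-1/2}\sfa\lesssim\La\sfm^{-1/2}\sfa .
\]
In \eqref{traces}, the leading terms of $f'(1)$ and $f(1)$ are a real and an imaginary multiple of $\psi_*$. Also $\sfm+\omega\gtrsim\La$. So the left side is $\gtrsim\sfm\sfa$. Hence $\sfm^{3/2}\lesssim\La$, a contradiction.

\emph{Case II: $\La^{-4/3}Q(1)$ is bounded below.} Then $\omega\gtrsim\La$, and $|f(1)|$ is comparable to $\sfa$. Let $\varrho=(|Q(1)|+\La^{4/3})^{-1/2}$. By \eqref{key}, $\sfb^2\lesssim\varrho\sfa^2$. The functions $g(x)=f(1+\varrho x)/f(1)$ are therefore bounded in $L^2(0,4h/\varrho)$. They satisfy $g(0)=1$ and, by \eqref{traces}, $|g'(0)|\lesssim1$.

The energy identity of the symmetric system on $[1,y]$, together with \eqref{coer}, gives $|W(y)|^2\lesssim\sfa^2+|W_P(y)|^2$. So, for each fixed $L$, the rescaled source satisfies
\[
\Big\|\frac{\varrho^2r(1+\varrho x)}{f(1)}\Big\|_{L^2(0,L)}\lesssim\varrho^{3/2}\La\,\frac{(L\varrho)^{1/2}\sfa+\sfb}{\sfa}\longrightarrow0 .
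\]
Hence $g$ converges locally uniformly to a function $g_\infty\in L^2(0,\infty)$ with $g_\infty(0)=1$ and
\[
g_\infty''+(Q_0+Q_1x)g_\infty=0,\qquad Q_0=\lim\varrho^2Q(1),\quad Q_1=\lim\varrho^3Q'(1).
\]
If $\La^{-4/3}Q(1)\to+\infty$, then $(Q_0,Q_1)=(1,0)$. Otherwise $Q(1)=O(\La^{4/3})$. Then $\sfk\gtrsim\La$, and $Q'(1)\gtrsim\La^2$ because $(a^2/y^2)'<0$. So $Q_1>0$, and we have Airy's equation on its oscillatory side, where nonzero solutions have amplitude of order $x^{-1/4}$. In neither case is there a nonzero solution in $L^2(0,\infty)$. This contradiction completes the proof.
\end{proof}

\subsection{The spectrum and linear decay}

\begin{proof}[Proof of Theorem \ref{spec}]
We show in Appendix \ref{appB} that, for $k_*$ large and $\re s>-A-1$, the operator $s-\cA$ is Fredholm of index zero on each $\cH_Y$. By Proposition \ref{res}, it is invertible when $\re s\ge-A$ and $\La\ge\La_0$. What remains is a finite set of harmonics and a compact set of values of $s$. There the analytic Fredholm theorem gives finitely many eigenvalues, each of finite algebraic multiplicity.
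\end{proof}

From now on $A=1$. Let $\Pi$ be the sum of the Riesz projections of the eigenvalues with $\re s\ge0$. It has finite rank, is bounded on $\cH$, and preserves real functions. Choose $\delta\in(0,\frac14)$ with $3\delta\le\la-1$ such that no eigenvalue satisfies $-4\delta\le\re s<0$. In the rest of the paper, $C^j$ norms of time-dependent functions include time derivatives.

\begin{lemma}\label{decay}
There is $K'$ with the following property. If $z$ is smooth on $[0,\tau_1]$, with $\p_\tau z=\cA z+f$ and $\cC z=0$, then uniformly in $\tau_1$
\[
\int_0^{\tau_1}e^{8\delta\tau}\|(1-\Pi)z\|_{L^2}^2\,d\tau\lesssim\|z|_{\tau=0}\|^2_{C^{K'}}+\sup_{\tau\le\tau_1}e^{10\delta\tau}\|f(\tau)\|_{C^{K'}}^2 .
\]
\end{lemma}

\begin{proof}
Subtract from $z$ a cut-off Taylor polynomial in $\tau$ at $\tau=0$. This preserves $\cC z=0$. We may then extend $z$ and $f$ by zero to $\tau<0$, with as many derivatives as we need. Extend $z$ beyond $\tau_1$ by a cut-off reflection, and take the Laplace transform.

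The multiplier $(s-\cA)^{-1}(1-\Pi)$ is holomorphic in $\re s\ge-4\delta$. Its norm from $\cH_Y$ to $L^2$ is $\lesssim(1+\La)^K$. By the Paley--Wiener theorem it defines a causal operator. So $(1-\Pi)z$ on $\tau\le\tau_1$ does not change if we replace the source beyond $\tau_1$ by a cut-off reflection of $f$. Apply Plancherel's theorem on the line $\re s=-4\delta$, and sum over $Y$.
\end{proof}

The unstable modes can be reached without touching the front.

\begin{lemma}\label{control}
Let $\mathcal X_0=\{(W,0):W\in C_c^\infty((1,y_1)\times\mathbb S^{d-1})\}$. Then $\Pi\mathcal X_0=\operatorname{ran}\Pi$.
\end{lemma}

\begin{proof}
We work in one $\cH_Y$. The space $\mathcal X_0$ lies in the domain of $\cA$ and is invariant under $\cA$. If the claim fails, the annihilator of $\Pi\mathcal X_0$ in $(\operatorname{ran}\Pi)^*$ contains an eigenvector of the transpose of $\cA$. Composing it with $\Pi$ gives a continuous functional $l\ne0$. This functional vanishes on $\mathcal X_0$ and on the range of $s-\cA$, for some $s$.

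Let $f$ be smooth. Take $\psi=0$, and choose $W|_{y=1}$ so that $\cC z=0$ and the last component of $(s-\cA)z=f$ holds. This is possible by \eqref{psi}. Near $y=1$ and near $y=y_1$ the other components form a regular ODE system. Solve it there and cut off. Then $f-(s-\cA)z\in\mathcal X_0$, so $l(f)=0$. Hence $l=0$, a contradiction.
\end{proof}

We fix a real subspace $\mathcal X\subset\mathcal X_0$ that $\Pi$ maps isomorphically onto the real part of $\operatorname{ran}\Pi$.

\section{Proof of the Main Theorem \ref{main}}\label{s6}

We use the local theory of Majda \cite{Ma} and M\'etivier \cite{Me} in the following form. A compressive shock in an ideal gas with positive pressure on both sides is uniformly stable. Smooth compatible data with such a shock generate a unique smooth single-shock solution, which depends continuously on the data. There is $k_0=k_0(d)$ such that this solution continues as long as its $C^{k_0}$ norm stays bounded and its states stay in a compact set of such shocks. By finite speed of propagation, the same holds on $y\le y_1$. We apply this only when $p_0>0$, and we use none of its constants.

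\emph{Step 1: reduction.} Assume first that $p_0>0$. Let $z=(\tU-\chi_0\psi\,\p_y\bar U,\psi)$. The nonlinear problem reads $\p_\tau z=\cA z+\mathfrak f$ and $\cC z=\mathfrak g$. Here $\mathfrak f$ and $\mathfrak g$ are smooth functions of $(y,\theta,\bv,\p\bv)$ of size $O(|\bv|^2+|\p\bv|^2+\mu)$. Subtract $\zeta_0(y)\mathfrak g$ from the components $(W_u,W_S)$ of $z$, and call the result $z^\natural$. Then
\begin{equation}\label{nat}
\p_\tau z^\natural=\cA z^\natural+f,\qquad\cC z^\natural=0,\qquad\|f\|_{C^{K'}}\lesssim\|\bv\|^2_{C^{K'+2}}+\mu .
\end{equation}
We may assume $K'\ge k_*$. Fix $j\ge\max(K'+2,\,k_0,\,k+5,\,10)$. Choose a new, larger $n$ with
\begin{equation}\label{nchoice}
(4\delta+\Theta_0)\frac{j+4}n\le\delta .
\end{equation}
This is possible because $\Theta_0$ does not depend on $n$. Put $k_1=n+6$.

Give $\operatorname{ran}\Pi$ a Euclidean norm in which $\re\langle\cA x,x\rangle\ge-\delta|x|^2$. Let $\bar\varepsilon=L\varepsilon$, where $L$ is a large constant fixed below. We consider $\xi\in\mathcal X$ with $|\Pi\xi|\le2\bar\varepsilon$. The data $(\tU_0+\xi,\psi_0)$ are compatible, and $\cD\lesssim\bar\varepsilon$. Set
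\[
x(\tau)=e^{5\delta\tau}\Pi z^\natural(\tau).
\]

\emph{Step 2: the bootstrap.} We claim that there is $C_1$, independent of $L$ and $p_0$, such that as long as $|x|\le\bar\varepsilon$, the solution exists and
\begin{equation}\label{boot}
\|\bv(\tau)\|_{C^j}\le C_1\bar\varepsilon e^{-3\delta\tau}.
\end{equation}
Assume this bound with $2C_1$ in place of $C_1$ on $[0,\tau_1]$. For small $\varepsilon_0$, \eqref{H} holds, and \eqref{nat} gives
\begin{equation}\label{fsmall}
\|f(\tau)\|_{C^{K'}}\lesssim(C_1^2\bar\varepsilon^2+\varepsilon)e^{-6\delta\tau}.
\end{equation}
We may assume $C_1^2\bar\varepsilon\le1$. Lemma \ref{decay} and the bound on $x$ give the first inequality below, and Theorem \ref{high} then gives the second:
\[
\int_0^{\tau_1}e^{8\delta\tau}\|(\tU,\psi)\|^2_{L^2}\,d\tau\lesssim\bar\varepsilon^2,\qquad\int_0^{\tau_1}e^{-2\Theta_0\tau}\|\p^{\le n}\bv\|^2_{L^2}\,d\tau\lesssim\bar\varepsilon^2 .
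\]
Interpolate between them on the slab $[\tau-1,\tau]$. By Sobolev embedding and \eqref{nchoice},
\[
\|\bv(\tau)\|_{C^j}\lesssim\bar\varepsilon e^{-3\delta\tau},
\]
with a constant independent of $C_1$. This fixes $C_1$ and improves the assumption. The claim follows by continuity and the local theory.

\emph{Step 3: the choice of $\xi$.} By \eqref{nat} and \eqref{fsmall}, whenever $|x|$ reaches $\bar\varepsilon$ we have
\[
\frac d{d\tau}|x|\ge4\delta\bar\varepsilon-C(C_1^2\bar\varepsilon^2+\varepsilon)>0,
\]
if $L$ is large and then $\varepsilon_0$ is small. For the same reason $|x(0)-\Pi\xi|\le\bar\varepsilon/2$.

Suppose that, for every $\xi$ in the ball $|\Pi\xi|\le2\bar\varepsilon$, there is a first time $\tau_*(\xi)\ge0$ at which $|x|\ge\bar\varepsilon$. The crossing is transversal, so $\tau_*$ is continuous. Then $\xi\mapsto x(\tau_*)/|x(\tau_*)|$ maps the ball continuously to the sphere. On the boundary $\tau_*=0$, and the map is homotopic to $\Pi\xi/|\Pi\xi|$. This contradicts Brouwer's theorem. So for some $\xi$ the solution is global on $y\le y_1$ and satisfies \eqref{boot}.

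\emph{Step 4: zero pressure ahead.} Let $p_0=0$. Keep the formal front of the data, and replace $p_0$ by a small $p'>0$. Each Taylor coefficient that compatibility prescribes at $y=1$ changes by $O(p')$. By Borel's lemma there are data compatible with $p'$ that converge to the given data in $C^{k_1}$ as $p'\to0$. The bounds of Steps 2 and 3 are uniform in $p'$. Along a subsequence, the corrections converge in $\mathcal X$, and the solutions converge in $C^{j-1}$ on compact time intervals. The limit solves the problem with $p_0=0$ and satisfies \eqref{boot} in $C^{j-1}$. This proves (ii) for all $p_0\ge0$.

\emph{Step 5: the exterior.} For $r>0$, define $t_r$ by $R(t_r)=\min(1,4r/y_1)$. Consider the solution at time $t_r$ on the annulus $r/2\le|x|\le4r$. Rescale lengths by $r$ and times by $r^\la$. By \eqref{boot}, or by the assumption on the data if $t_r=-1$, the rescaled state differs from Guderley's by $O(\varepsilon\min(1,r)^\delta)$ in $C^{j-1}$. The rescaled time left before $t=0$ is at most $(4/y_1)^\la$.

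Guderley's flow is smooth up to $t=0$ on this annulus, with positive density and sound speed. For $y_1$ large, the domain of determinacy of the annulus contains $\{r\le|x|\le3r,\ t_r\le t\le0\}$. The classical stability theorem for symmetric hyperbolic systems gives a $C^k$ solution on this set, with the same bound on the difference. These solutions agree with each other, and with the solution on $y\le y_1$, by local uniqueness. The sets cover the rest of space-time up to $t=0$. This proves (i) and (iii). \qed

\appendix

\section{Proof of Lemma \ref{mono}}\label{appA}

We regard all quantities as functions of $V$ along the graph $C(V)$ of Theorem \ref{jls}. The function $1+V-C(V)$ has derivative at least $1$, and it changes sign. So it has exactly one zero $V_*$, which is simple. By \eqref{ode}, $\mathsf F=\mathsf G=0$ there.

Since $1+V\ge\frac{\ga-1}{\ga+1}$, $\ga\le3$ and $m\le2$,
\[
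f_2'\ge(\ga-1)\Big(\frac{2+m(\ga-1)}{\ga+1}-\frac m2\Big)=\frac{(\ga-1)(4+m(\ga-3))}{2(\ga+1)}>0 .
\]
Also $f_1>0$, $f_1'<0$ and $dC/dV\le0$. Hence $C^2f_1-f_2$ has negative derivative. So $V_*$ is the only zero of $\mathsf F$, and it is simple.

Now $\mathsf F=\mathsf G\,dC/dV$. It follows that $dC/dV$ never vanishes, and that $\mathsf G$ vanishes only at $V_*$, simply. So the right side of the first equation in \eqref{ode} never vanishes. As $V$ runs from $-\frac2{\ga+1}$ to $0$, we conclude that $V'>0$ and $C'<0$. \qed

\section{The Fredholm property}\label{appB}

On $\cH_Y$, the equation for $W$ is an ODE system in $y$ with some number $n_Y\le d+2$ of components. Diagonalise the coefficient of $\p_y$, whose eigenvalues are $w$ and $w\pm c$. Only $w-c=y(1+V-C)$ vanishes. It does so only at $y_s$, and with positive derivative, by Lemma \ref{mono}. On the domain of $\cA$, the other $n_Y-1$ components therefore lie in $H^{k_*+1}$, and their zero-order terms are compact.

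Modulo compact operators the system is thus triangular. Its diagonal consists of $n_Y-1$ copies of $\p_y:H^{k_*+1}\to H^{k_*}$, each of index $1$, and one degenerate entry. Put $x=y-y_s$. After multiplication and conjugation by nonvanishing smooth functions, the degenerate entry is $x\p_x+b$, acting from $\{f\in H^{k_*}:xf'\in H^{k_*}\}$ to $H^{k_*}$. The constant $b$ is an affine function of $s$ with positive slope. For $k_*$ large we have $\re b+k_*>\frac12$ throughout $\re s>-A-1$.

On $f^{(k_*)}$ the operator acts as $x\p_x+b+k_*$. This is invertible on $L^2$, with inverse
\[
g\mapsto\int_0^1t^{b+k_*-1}g(tx)\,dt .
\]
On the first $k_*$ Taylor coefficients of $f$ at $x=0$ it acts as a square matrix. So the degenerate entry has index $0$, and the system for $W$ has index $n_Y-1$.

Finally, we add one unknown $\psi$, one equation for $\psi$, and the $n_Y-1$ conditions $\cC z=0$. The index of $s-\cA$ is therefore $0$. \qed

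\end{document}
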